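\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\sM}{\mathscr M}
\newcommand{\sX}{\mathscr X}
\newcommand{\sS}{\mathsf S}
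\newcommand{\PP}{\mathbf P}
\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title[K-moduli of blow-ups along complete intersections]{K-moduli of blow-ups along $(2,3)$-complete intersections in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 3$. We prove that the blow-ups of $\bP^n$ along complete intersections of a quadric and a cubic are closed under K-semistable degeneration, and that their K-moduli stack is a VGIT quotient stack with an explicit slope. For $n=3$ this is a theorem of Liu and Zhao. It follows that the blow-up along every smooth such center is K-stable. For arbitrary degrees $2\leq a\leq b\leq n$ we determine when the K-moduli space is non-empty, and we show that the same description holds for $(a,b)=(2,2)$ and fails for $a\geq 4$. The limits are controlled by the stability of the tangent sheaf, varieties of minimal degree and the concavity of restricted volumes.
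\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

K-polystable Fano varieties of fixed dimension and volume are parametrized by a projective scheme, the K-moduli space; see \cite{Xu25}. Its construction does not tell us which singular varieties appear as limits of a given family. The \emph{moduli continuity method} answers this question by restricting the geometry of a limit until it can be located in a GIT parameter space. It has been carried out for del Pezzo surfaces \cite{OSS16}, intersections of two quadrics \cite{SS17}, and cubic threefolds and fourfolds \cite{LX19,Liu22}, among others.

Higher Picard rank brings a further difficulty: the limit of a nef divisor need not be nef, or even $\bQ$-Cartier. Liu and Zhao \cite{LZ24} overcame it for the blow-ups of $\bP^3$ along $(2,3)$-complete intersection curves, and identified their K-moduli space with the VGIT quotient of slope $\frac{22}{51}$ from \cite{CMJL14}. Their approach has since been extended to other Fano threefolds \cite{KLPZ26,CKSZ26}. It rests on anticanonical K3 surfaces and on local volumes of threefold singularities. In this paper we prove the theorem of Liu and Zhao in all dimensions, by an argument that uses neither.

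Fix $n\geq3$. For $2\leq a\leq b\leq n$, the blow-up of $\bP^n$ along a smooth $(a,b)$-complete intersection is Fano. Let $\sM^K_{n;a,b}$ be the closure of the locus of K-semistable such blow-ups in the K-moduli stack, with its reduced structure, and let $\overline M^K_{n;a,b}$ be its good moduli space. Let $\PP$ be the parameter space of pairs of equations recalled in Section \ref{sec:git}. Put
\[
t_n:=\frac{2(n-1)^{n+1}-2(2n-1)(n-2)^n}{6(n-1)^n+3(n-2)^{n+1}} .
\]
Thus $t_3=\frac{22}{51}$ and $t_4=\frac{131}{291}$.

\begin{theorem}\label{main1}
Let $n\geq 3$ and $(a,b)=(2,3)$.
\begin{enumerate}
\item Each variety parametrized by $\sM^K_{n;2,3}$ is the blow-up of $\bP^n$ along a $(2,3)$-complete intersection. In particular, it has Gorenstein canonical singularities.
\item The stack $\sM^K_{n;2,3}$ is non-empty, and it is a smooth connected component of the K-moduli stack. The space $\overline M^K_{n;2,3}$ is normal and projective.
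\item Blowing up induces isomorphisms
\[
[\PP^{\rm ss}(t_n)/\PGL(n+1)]\simeq \sM^K_{n;2,3},\qquad \PP\sslash_{t_n}\PGL(n+1)\simeq\overline M^K_{n;2,3}.
\]
\end{enumerate}
\end{theorem}

For $n=4$ we obtain a $19$-dimensional K-moduli space of Fano fourfolds which is birational to the moduli space of K3 surfaces of degree six.

The theorem reduces K-stability to a condition on the equations. A \emph{weight} $w$ is a choice of homogeneous coordinates $x_0,\dots,x_n$ and of integers $w_0,\dots,w_n$, not all zero, with $\sum w_i=0$. For a form $f\neq0$, let $w(f)$ be the least weight of a monomial of $f$.

\begin{theorem}\label{main2}
Let $C=\{q=g=0\}\subseteq\bP^n$ be any complete intersection with $\deg q=2$ and $\deg g=3$, and let $X=\Bl_C\bP^n$. Then $X$ is a K-semistable (resp.\ K-stable) $\bQ$-Fano variety if and only if
\[
w(q)+t_n\,w(g+\ell q)\leq 0\qquad(\text{resp. }<0)
\]
for all weights $w$ and all linear forms $\ell$. It is K-polystable if and only if $C$ is GIT-polystable for the slope $t_n$. If $C$ is smooth, then $X$ is K-stable and admits a K\"ahler--Einstein metric.
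\end{theorem}

It is natural to ask whether the degrees can be arbitrary as well. The answer is negative.

\begin{theorem}\label{main3}
Let $n\geq3$ and $2\leq a\leq b\leq n$.
\begin{enumerate}
\item The stack $\sM^K_{n;a,b}$ is non-empty if and only if
\begin{equation}\label{eq:star}
a^2n(n+1)\int_0^1u\,\big(n+1-a-(b-a)u\big)^{n-1}du\ \geq\ (n+1-a)^{n+1}.
\end{equation}
This holds if $a=b$ and fails if $b\geq 2a$.
\item For $(a,b)=(2,2)$, all parts of Theorem \ref{main1} hold, with $\PP$ the Grassmannian of pencils of quadrics and its Pl\"ucker polarization.
\item If $a\geq4$ and $\sM^K_{n;a,b}$ is non-empty, then it contains a variety that is not the blow-up of $\bP^n$ along an $(a,b)$-complete intersection.
\end{enumerate}
\end{theorem}

So the only degrees for which we do not decide the analogue of Theorem \ref{main1}(1) are $(3,3)$, $(3,4)$ and $(3,5)$. For $n\geq 4$ we do not translate Theorem \ref{main2} into a list of singularities, as \cite{LZ24} does for $n=3$.

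In dimension three, Theorems \ref{main1} and \ref{main2} are proved in \cite{LZ24}, and the K-stability of the smooth members is also proved in \cite{GGV24}. The case $n=3$ of Theorem \ref{main3}(2) is due to Papazachariou \cite{Pap22}. Our proofs do not use these results.

\subsection*{Sketch of proof}
The overall plan is the moduli continuity method as in \cite{LZ24}. The new part is the analysis of a K-polystable limit $X$ in Section \ref{sec:limits}.

The hyperplane class and the strict transform of the quadric specialize to Weil divisors $H$ and $Q$ with $-K_X\sim(n-1)H+Q$. We make no attempt to prove that they are $\bQ$-Cartier. Instead we study the map $\varphi\colon X\dashrightarrow\bP^n$ given by the limits of the linear forms. Suppose that it is not dominant. The semistability of $T_X$, proved in \cite{DGP24}, forces the image to have sectional genus zero, and the classification of varieties of minimal degree then shows that the image is a hypersurface. A twisted top form on this hypersurface gives a vector field on $X$ vanishing along $Q$. As $\Aut(X)$ is reductive, we obtain a $\bG_m$-action fixing a prime divisor $F\sim Q$ pointwise, so that $\beta_X(F)=0$. On the other hand, concavity of restricted volumes shows that $\beta_X(F)$ equals $\beta(Q)$ on the general fiber, which is positive. Hence $\varphi$ is dominant. One more $\beta$-invariant shows that the limiting equations are coprime.

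The method needs one K-semistable member to start from. In Section \ref{sec:sym} we find one whose quotient by a reflection group is toric. Section \ref{sec:moduli} compares $\beta$-invariants with Hilbert--Mumford weights and completes the proofs.

\section{Preliminaries}

We work over $\bC$. Throughout, $n\geq3$, $N:=n+1$, $\sS:=\bC[x_0,\dots,x_n]$ and $s_+:=\max(s,0)$. Unless stated otherwise, $2\leq a\leq b\leq n$.

\subsection{Geometry of the blow-ups}\label{sec:geom}
Let $f\in\sS_a$ and $g\in\sS_b$ be coprime, let $I=(f,g)$, and let $C\subseteq\bP^n$ be the subscheme they define. Let $\bF=\bP(\cO\oplus\cO(b-a))\to\bP^n$, with hyperplane class $H$ and tautological class $L$. The nef cone of $\bF$ is spanned by $H$ and $L$, and its Cox coordinates $x_i,v,u$ have classes $H$, $L$, $L-(b-a)H$. The blow-up $\pi\colon X_C\to\bP^n$ along $C$ is the ample divisor
\[
X_C=\{vf=ug\}\in|L+aH|.
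\]
It is integral and Gorenstein. Let $E$ be the exceptional Cartier divisor and let $Q=X_C\cap\{u=0\}\simeq\{f=0\}$. Then
\[
L\sim bH-E,\qquad Q\sim aH-E,\qquad -K_{X_C}\sim NH-E\sim(N-b)H+L,
\]
so $-K_{X_C}$ is ample. We have $H^0(X_C,kH-mE)=(I^m)_k$ for $m\geq0$, and there is the standard resolution
\begin{equation}\label{eq:res}
0\longrightarrow\bigoplus_{j=1}^m\sS e'_j\longrightarrow\bigoplus_{j=0}^m\sS e_j\longrightarrow I^m\longrightarrow0,\qquad e'_j\mapsto ge_j-fe_{j-1},\quad e_j\mapsto f^jg^{m-j}.
\end{equation}
Thus the Hilbert function of $I^m$ depends only on $a$ and $b$. For any $1\leq a\leq b$, the limit $\Phi_{a,b}(d):=\lim_m n!\,m^{-n}\dim(I^m)_{dm}$ is
\begin{equation}\label{eq:Phi}
\Phi_{a,b}(d)=\frac{b(d-a)_+^n-a(d-b)_+^n}{b-a}\quad(a<b),\qquad \Phi_{a,a}(d)=(d-a)_+^n+na(d-a)_+^{n-1}.
\end{equation}
We write $V:=\Phi_{a,b}(N)=(-K_{X_C})^n$.

\subsection{K-stability and K-moduli}
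A \emph{$\bQ$-Fano variety} is a projective klt variety $X$ with $-K_X$ ample. For a prime divisor $F$ over $X$ with log discrepancy $A_X(F)$, put
\[
S_X(F)=\frac1{(-K_X)^n}\int_0^\infty\vol(-K_X-sF)\,ds,\qquad\beta_X(F)=A_X(F)-S_X(F).
\]
The same formula defines $S_X(B)$ for any non-zero effective Weil divisor $B$ on $X$, volumes being defined by counting sections. We use the following known results.

\begin{theorem}\label{known}
Let $X$ be a $\bQ$-Fano variety.
\begin{enumerate}
\item \textup{(\cite{Fuj19,Li17,Zhu21})} $X$ is K-semistable if and only if $\beta_X(F)\geq0$ for all $F$. If a finite group acts on $X$, it suffices to test invariant prime divisors over $X$.
\item \textup{(\cite[Theorem 4.1]{BX19}, \cite[Lemma 3.1]{LWX21})} If $X$ is K-semistable and $\beta_X(F)=0$, then the $\Proj$ of the associated graded ring of the anticanonical ring with respect to $\ord_F$ is a K-semistable $\bQ$-Fano variety.
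\item If $X$ is K-polystable, then $\Aut(X)$ is reductive \cite{ABHLX20} and $X$ has a K\"ahler--Einstein metric \cite{LXZ22}. Hence $T_X$ is slope semistable with respect to $-K_X$ \cite[Theorem A]{DGP24}.
\end{enumerate}
\end{theorem}

\begin{theorem}[K-moduli theorem; see \cite{Xu25}]
K-semistability is open in $\bQ$-Gorenstein families. The K-semistable $\bQ$-Fano varieties of dimension $n$ and volume $V$ form an Artin stack $\sM^K_{n,V}$ of finite type with a projective good moduli space. Its closed points are the K-polystable varieties.
\end{theorem}

We will compute $\beta$-invariants on $\bP^n$ as follows.

\begin{lemma}\label{lem:beta}
Let $X$ be a $\bQ$-Fano variety of volume $V$ with a birational map to $\bP^n$. Assume that for sufficiently divisible $m$ this map identifies $H^0(X,-mK_X)$ with a subspace $R_m\subseteq H^0(\bP^n,-mK_{\bP^n})=\sS_{mN}$. For a prime divisor $F$ over $\bP^n$, let
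\[
\phi_F(s)=\lim_m n!\,m^{-n}\dim\{P\in R_m:\ord_FP\geq ms\}.
\]
Then $\phi_F$ is continuous, $\phi_F(0)=V$, and $\beta_X(F)=A_{\bP^n}(F)-\frac1V\int_0^\infty\phi_F(s)\,ds$.
\end{lemma}

\begin{proof}
Let $\tau\in H^0(X,-mK_X)$ correspond to $P$. Then
\[
\ord_F\tau-mA_X(F)=\ord_FP-mA_{\bP^n}(F),
\]
because both sides equal the order along $F$ of the corresponding rational section of $-m(K_{X'}+F)$ on a common model $X'$. So the two filtrations differ by a shift, and the lemma follows from continuity of the volume.
\end{proof}

\subsection{GIT for complete intersections of codimension two}\label{sec:git}
If $a=b$, let $\PP=\Gr(2,\sS_a)$. If $a<b$, let $\PP$ be the projective bundle of pairs $([f],[g])$ with $0\neq f\in\sS_a$ and $0\neq g\in\sS_b/f\sS_{b-a}$. Let $U\subseteq\PP$ be the open set where $f$ and $g$ are coprime; its points are the $(a,b)$-complete intersections. The varieties $X_C$ form a flat $\PGL(N)$-equivariant family over $U$. Let $U^K\subseteq U$ be the open set where $X_C$ is a K-semistable $\bQ$-Fano variety.

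For $(a,b)=(2,3)$, the polarization of \emph{slope} $t$ is $\eta+t\xi$, where $\eta$ is the hyperplane class of the space of quadrics and $\xi$ is the relative $\cO(1)$. For $a=b$ we use the Pl\"ucker polarization and set $t=1$. In both cases the Hilbert--Mumford criterion says that a point of $\PP$ is semistable (resp.\ stable) if and only if
\begin{equation}\label{eq:HM}
w(f)+t\,w(g)\leq0\qquad(\text{resp. }<0)
\end{equation}
for all weights $w$ and all pairs $(f,g)$ representing it. For a given $w$ one can choose the pair so that the lowest weight parts satisfy $\ini f\nmid\ini g$. Then $(\ini f,\ini g)$ is the limit under the one-parameter subgroup, and the left side of \eqref{eq:HM} is the Hilbert--Mumford weight up to sign.

\begin{theorem}[{\cite[\S1.3 and \S2]{Ben14}}]\label{benoist}
If $a=b$, every smooth complete intersection is stable. If $(a,b)=(2,3)$, then $\eta+t\xi$ is ample exactly for $0<t<\frac12$, and every smooth complete intersection is stable for $\frac2{3n}<t<\frac12$.
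\end{theorem}

\subsection{Numerical invariants}
The monomials in $(x_0^a,x_1^b)^m$ of degree $mN$ are described asymptotically by the polytope
\[
\Delta=\Big\{y\in\mathbb R_{\geq0}^{N}:\ \sum y_i=N,\ \ \frac{y_0}a+\frac{y_1}b\geq1\Big\}.
\]
Normalize Lebesgue measure $\nu$ so that $\nu(\Delta)=V$, and write the barycenter of $\Delta$ as
\[
(a\alpha,\ b\gamma,\ \sigma,\dots,\sigma).
\]
By \eqref{eq:res}, volumes on a smooth $X_C$ can be computed from this monomial ideal. For $s\geq0$ we get
\begin{align}
\vol(-K_{X_C}-sH)&=\nu\{y_2\geq s\}=\Phi_{a,b}(N-s),\label{eq:volH}\\
\vol(-K_{X_C}-sQ)&=\nu\{y_0\geq as\}=na\int_s^\infty r(u)^{n-1}du,\label{eq:volQ}
\end{align}
where $r(s):=\big(N-as-b(1-s)_+\big)_+$. In particular
\begin{equation}\label{eq:alpha}
S_{X_C}(H)=\sigma,\qquad V=na\int_0^\infty r(s)^{n-1}ds,\qquad S_{X_C}(Q)=\alpha=\frac{na}V\int_0^\infty s\,r(s)^{n-1}ds.
\end{equation}

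\begin{lemma}\label{lem:num}
\begin{enumerate}
\item We have $\gamma\leq\alpha$, $\alpha>\frac12$ and $\sigma<1$.
\item The inequality $\alpha\leq1$ is equivalent to \eqref{eq:star}. If $a=b$ then $\alpha<1$, and if $b\geq2a$ then $\alpha>1$.
\item If $(a,b)=(2,2)$ or $(2,3)$, then $\alpha<1$ and $\sigma>\frac12$.
\item If $(a,b)=(2,3)$, then $(\gamma-\frac\sigma3)/(\alpha-\frac\sigma2)=t_n$ and $\frac2{3n}<t_n<\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pair $(i,j)=(y_0/a,y_1/b)$ has density proportional to $(N-ai-bj)_+^{n-2}$ on the symmetric region $i,j\geq0$, $i+j\geq1$. For $i>j$ the density at $(i,j)$ is at least that at $(j,i)$, so $\gamma\leq\alpha$. Clearly $\alpha+\gamma>1$. Hence $\alpha>\frac12$ and $(n-1)\sigma=N-a\alpha-b\gamma<n-1$.

(2) By \eqref{eq:alpha},
\[
\frac{V(1-\alpha)}{na}=\int_0^1u\big(N-a-(b-a)u\big)^{n-1}du-\int_0^\infty u\,(N-a-au)_+^{n-1}du.
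\]
The last integral is $(N-a)^{n+1}/(a^2nN)$, which gives the first two claims. If $b\geq2a$, the second integrand is at least the first on $[0,1]$, and it is positive at $u=1$ because $N>b\geq 2a$. So $\alpha>1$.

(3), (4) For $(2,2)$, formula \eqref{eq:volH} gives $\sigma=\frac{(n-1)(3n+1)}{(n+1)(3n-1)}>\frac12$. For $(2,3)$, put $k=n-2$, $\kappa=(1+\frac1k)^n$ and $D=N(3\kappa-2)$. Integrating, and using $2\alpha+3\gamma+(n-1)\sigma=N$, we find
\begin{align*}
D\sigma&=3(n-1)\kappa-2(n-2),& 2D(1-\alpha)&=3(n-1)\kappa-4(2n-1),\\
D(\alpha-\tfrac\sigma2)&=6\kappa+3(n-2),& D(\gamma-\tfrac\sigma3)&=2(n-1)\kappa-2(2n-1).
\end{align*}
This gives $\sigma>\frac{n-1}{n+1}\geq\frac12$ and the formula for $t_n$. Since $\kappa>e(1+\frac1k)>\frac{8n}{3(n-1)}$, we get $\alpha<1$.

The inequality $t_n<\frac12$ is equivalent to $(4k-2)\kappa<11k+12$. The classical bound $(1+\frac1k)^k<e\frac{2k+1}{2k+2}$ gives $(4k-2)\kappa<4e(k+1)<11(k+1)$, as required. Finally, $\alpha<1$ gives $D(\gamma-\frac\sigma3)>\frac{n-1}2\kappa$, while $D(\alpha-\frac\sigma2)<3n\kappa$. So $t_n>\frac{n-1}{6n}\geq\frac2{3n}$ for $n\geq5$. The values $t_3$ and $t_4$ are checked directly.
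\end{proof}

\section{Blow-ups with toric quotient}\label{sec:sym}

In this section we decide when K-semistable members exist. The use of Galois covers whose ramification divisors have no common point goes back to \cite{AGP06}. For $(n,a,b)=(3,2,3)$, existence is known from \cite[Proposition 4.33]{ACC23}, and the center below is Bring's curve.

Define finite groups $\Gamma\subseteq G$ and forms $f,g$ as follows.
\begin{itemize}
\item If $a<b$, let $\Gamma=G=\mathfrak S_{n+2}$ act on $\{\sum z_i=0\}\subseteq\bC^{n+2}$. The ring of invariants is freely generated by the power sums $p_2,\dots,p_{n+2}$. Take $f=p_a$ and $g=p_b$.
\item If $a=b$, let $\Gamma$ be the group of diagonal matrices whose entries are $a$-th roots of unity, and let $G$ be generated by $\Gamma$ and the cyclic permutation of the coordinates. Take $f=\sum x_i^a$ and $g=\sum\zeta^ix_i^a$, where $\zeta$ is a primitive $N$-th root of unity.
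\end{itemize}
In both cases $G$ acts irreducibly on $\bC^N$ and preserves $C^{\rm sym}:=\{f=g=0\}$. Moreover $\sS^\Gamma=\bC[f_0,\dots,f_n]$ is a polynomial ring with $f_0=f$ and $f_1=g$.

\begin{prop}\label{prop:exist}
If $\alpha\leq1$, then $C^{\rm sym}\in U^K$. If $\alpha>1$, then $U^K=\emptyset$.
\end{prop}

\begin{proof}
If $C$ is smooth, then $\{f=0\}$ is smooth along its ample divisor $C$. It therefore has isolated singularities and is integral. Thus $Q$ is prime and $\beta_{X_C}(Q)=1-\alpha$. As $U$ is irreducible and $U^K$ is open, the second claim follows.

Assume $\alpha\leq1$ and put $X=X_{C^{\rm sym}}$. We first check that $X$ is klt. The hypersurface $\{f=0\}$ is smooth if $a=b$. If $a<b$, a singular point $z$ satisfies $z_i^{a-1}=c\neq0$ for all $i$. The Hessian there is proportional to $\sum dz_i^2/z_i$, and its kernel on $\{\sum dz_i=0\}$ is the line spanned by $z$. So $\{f=0\}$ has at worst ordinary double points, and $(\bP^n,\{f=0\})$ is plt by inversion of adjunction. The singular locus of $X$ lies in the union of $E\cap\{v=0\}$ and the fibers over these points, so $X$ is normal. For every divisor $F$ exceptional over $\bP^n$,
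\[
A_X(F)=A_{\bP^n}(F)-\ord_F(I)\geq A_{\bP^n}(F)-\ord_F(f)>0 .
\]
Hence $X$ is $\bQ$-Fano.

Let $\rho\colon X\to W=X/\Gamma$, and write $-K_X=\rho^*\Lambda$ with $\Lambda$ an ample $\bQ$-divisor. Since $(I^m)^\Gamma=(f_0,f_1)^m\sS^\Gamma$, the pair $(W,\Lambda)$ is toric. Its polytope is $\Delta$, in the coordinates $\epsilon_k=y_k/\deg f_k$. This polytope is simple, so $W$ is $\bQ$-factorial. The facets are cut out by the functions $\epsilon_k$ and $\epsilon_0+\epsilon_1-1$, whose linear parts are positive integer multiples of the primitive normals. Their values at the barycenter are
\[
\alpha,\qquad\gamma,\qquad\sigma/\deg f_k\ \ (k\geq2),\qquad\alpha+\gamma-1,
\]
and all are at most $1$ by Lemma \ref{lem:num}(1). The stability threshold of a polarized toric variety is computed by a toric boundary divisor \cite[Corollary 7.16]{BJ20}. Therefore $S(\Lambda;\mathrm v)\leq A_W(\mathrm v)$ for every divisorial valuation $\mathrm v$ on $W$, where $S(\Lambda;\cdot)$ is the $S$-invariant for the polarization $\Lambda$.

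Let $F$ be a $G$-invariant prime divisor over $X$, and let $\mathrm v=\ord_F|_{\bC(W)}$. The center of $F$ on $\bP^n$ is irreducible and $G$-invariant, so it spans $\bP^n$. A ramification divisor of $\rho$ is fixed pointwise by a non-scalar element of $\Gamma$, so its image in $\bP^n$ lies in a proper linear subspace. Hence no ramification divisor contains the center of $F$, and $A_X(F)=A_W(\mathrm v)$. Since $F$ is the only prime divisor above its image in the quotient, and volumes are multiplied by the degree under finite pull-back, $S_X(F)=S(\Lambda;\mathrm v)$. Thus $\beta_X(F)\geq0$, and Theorem \ref{known}(1) applies.
\end{proof}

\section{K-polystable limits in one-parameter families}\label{sec:limits}

In this section $a=2$ and $b\in\{2,3\}$. Let $R$ be the local ring of a smooth curve at a closed point, and let $\bK$ be its fraction field.

\begin{theorem}\label{thm:limit}
Let $\sX\to\Spec R$ be a $\bQ$-Gorenstein family of $\bQ$-Fano varieties whose generic fiber is the blow-up of $\bP^n_\bK$ along a smooth $(2,b)$-complete intersection. If the central fiber $X$ is K-polystable, then $X\simeq X_C$ for some $C\in U$.
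\end{theorem}

\subsection{Specialization of divisors}
The scheme $\sX$ is normal, and it is smooth over $R$ along $X_{\rm reg}$. We specialize a divisor on $\sX_\bK$ by taking its closure and restricting to $X$. This preserves effectivity and the degree $\deg B:=B\cdot(-K)^{n-1}$. It also preserves linear equivalence, since $X$ is a principal prime divisor. If $\mathscr B$ is such a closure, then $H^0(\sX,\mathscr B)$ is a free $R$-module whose reduction injects into $H^0(X,\mathscr B|_X)$. So volumes do not decrease under specialization.

We keep the letters $H,E,Q$ for the specializations. They are effective Weil divisors on $X$ with
\begin{equation}\label{eq:classes}
-K_X\sim(n-1)H+Q,\qquad Q+E\sim2H.
\end{equation}
The support of $Q$ is connected, because it specializes a geometrically integral divisor. Put $h=\deg H$ and $\mu=V/n$. Then
\begin{equation}\label{eq:deg}
\deg Q=2(N-b)^{n-1},\qquad n\mu=V=(n-1)h+\deg Q.
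\end{equation}

\begin{lemma}\label{lem:reduced}
Every member of $|H|$ or $|Q|$ is reduced.
\end{lemma}

\begin{proof}
Let $B$ be such a member. By \eqref{eq:alpha} and Lemma \ref{lem:num}, $S_X(B)\geq\min(\sigma,\alpha)>\frac12$. If $B\geq2F$ for a prime divisor $F$, then $S_X(F)\geq2S_X(B)>1$, which contradicts K-semistability.
\end{proof}

A rational map from $X$ to a projective variety is defined in codimension one. So Cartier divisor classes pull back to Weil divisor classes on $X$.

\begin{lemma}\label{lem:slope}
Let $\psi\colon X\dashrightarrow T$ be a dominant map to a smooth projective variety of dimension $d\geq1$, and let $D$ be a divisor with $H^0(T,K_T+D)\neq0$. Then $\deg\psi^*D\geq d\mu$.
\end{lemma}

\begin{proof}
By Theorem \ref{known}(3), the sheaf $\Omega_X^{[1]}$ is semistable of slope $-\mu$. In codimension one it contains $\psi^*\Omega^1_T$, so $\deg\psi^*K_T\leq-d\mu$. On the other hand $\deg\psi^*(K_T+D)\geq0$.
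\end{proof}

\subsection{The limit linear system and varieties of minimal degree}
Let $\mathscr H$ be the closure in $\sX$ of the pull-back of a hyperplane. Choose an $R$-basis $x_0,\dots,x_n$ of $H^0(\sX,\mathscr H)$, and use it as the coordinate system on $\bP^n_\bK$. The restrictions of the $x_i$ to $X$ are linearly independent. They define a map
\[
\varphi\colon X\dashrightarrow\bP^n.
\]
Write $H\sim M+Z$, where $Z$ is the fixed part of this linear system. Let $Y$ be the closure of the image of $\varphi$, of dimension $d\geq1$ and degree $\delta$. As $Y$ is non-degenerate, $\delta\geq n-d+1$. Let $\widetilde Y\to Y$ be a resolution and $H_Y$ the pull-back of the hyperplane class. The pull-back of $H_Y$ to $X$ is $M$, and $\deg M\leq h$.

\begin{lemma}\label{lem:genus}
We have $h^0(\widetilde Y,H_Y)=\delta+d$ and $h^0(\widetilde Y,K_{\widetilde Y}+dH_Y)\geq\delta-1$.
\end{lemma}

\begin{proof}
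By \eqref{eq:deg}, $d\mu>\frac{d(n-1)}nh\geq(d-1)h$. So Lemma \ref{lem:slope} gives
\begin{equation}\label{eq:van}
H^0(\widetilde Y,K_{\widetilde Y}+(d-1)H_Y)=0.
\end{equation}
Cutting by general members of $|H_Y|$ gives smooth irreducible varieties $\widetilde Y=Y_d\supset\dots\supset Y_1$. Since $X$ is rationally connected \cite{Zha06}, so is $\widetilde Y$, and $H^1(\cO_{\widetilde Y})=0$. By Kawamata--Viehweg vanishing and descending induction, $H^1(\cO_{Y_k})=0$ for all $k\geq2$.

For $k\geq2$ and $j\geq0$, the cokernel of the restriction map
\[
H^0\big(K_{Y_k}+(k-1+j)H_Y\big)\longrightarrow H^0\big(K_{Y_{k-1}}+(k-2+j)H_Y\big)
\]
injects into $H^1(K_{Y_k}+(k-2+j)H_Y)$. This group is zero, by Kawamata--Viehweg vanishing if $k-2+j>0$ and by Serre duality if $(k,j)=(2,0)$. Taking $j=0$ and using \eqref{eq:van}, we see that $Y_1\simeq\bP^1$. Taking $j=1$ gives the second claim. Finally, $H^1(\cO_{Y_k})=0$ gives $h^0(Y_k,H_Y)=h^0(Y_{k-1},H_Y)+1$, and $h^0(Y_1,H_Y)=\delta+1$.
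\end{proof}

\begin{prop}\label{prop:dim}
We have $d\geq n-1$.
\end{prop}

\begin{proof}
Suppose $d\leq n-2$, so that $\delta\geq3$. By Lemma \ref{lem:genus}, $|H_Y|$ maps $\widetilde Y$ birationally onto a variety of minimal degree $\delta$ in $\bP^{\delta+d-1}$. By the theorem of del Pezzo and Bertini \cite{EH87}, this is the Veronese surface, a cone over it, or a rational normal scroll of type $(a_1,\dots,a_d)$ with $a_i\geq0$ and $\sum a_i=\delta$. The homogeneous coordinates of the scroll are $s_iz^j$ for $0\leq j\leq a_i$, where $z,s_2/s_1,\dots,s_d/s_1$ are algebraically independent.

In the Veronese case, or if some $a_i\geq2$, the space $H^0(X,M)$ contains non-zero sections $s,sz,sz^2$ with $z\in\bC(X)$ non-constant. Then the divisor of $s$ contains twice the polar divisor of $z$, contradicting Lemma \ref{lem:reduced}.

So we may assume $a_1=a_2=a_3=1$. In particular $d\geq3$ and $n\geq5$. Let $F$ be the polar divisor of $z$ on $X$. The sections $s_1,s_2,s_3$ lie in $H^0(X,M-F)$, so $F$ is reduced. Apply Lemma \ref{lem:slope} to $z\colon X\dashrightarrow\bP^1$ and to $[s_1:s_2:s_3]\colon X\dashrightarrow\bP^2$. We get
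\begin{equation}\label{eq:segre}
\deg F\geq\tfrac12\mu,\qquad h-\deg F\geq\tfrac23\mu.
\end{equation}
Thus $6h\geq7\mu$, which by \eqref{eq:deg} means $(7-n)h\geq7\deg Q$. This is false for $n\geq7$. It is false for $b=2$, where $\deg Q=\frac23h$. It is also false for $(n,b)=(6,3)$, where $h=7327$ and $\deg Q=2048$.

It remains to exclude $(n,b)=(5,3)$. Here $V=2586$ and $h=606$, so \eqref{eq:segre} gives $5\deg F\leq1306$. For divisible $m$, the map
\[
H^0(X,-mK_X-jF)\longrightarrow H^0(F,-mK_X|_F),\qquad\tau\mapsto(z^j\tau)|_F,
\]
has kernel $H^0(X,-mK_X-(j+1)F)$. Summing over $j$ gives $\vol(-K_X-sF)\geq V-5s\deg F$. Since $|H-F|\neq\emptyset$, we also have $\vol(-K_X-sF)\geq\Phi_{2,3}(6-s)$ by \eqref{eq:volH}. Hence any component $F_1$ of $F$ satisfies
\[
V\cdot S_X(F_1)\geq\int_0^2(2586-1306s)\,ds+\int_2^\infty\big(3(4-s)_+^5-2(3-s)_+^5\big)ds=2560+\frac{95}3>V.
\]
This contradicts K-semistability.
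\end{proof}

\subsection{Vector fields and restricted volumes}
We now exclude the possibility that $Y$ is a hypersurface.

\begin{lemma}\label{lem:Gm}
Suppose $d=n-1$. Then there are a prime divisor $F\sim Q$, not contained in $Z$, and a subgroup $\bG_m\subseteq\Aut(X)$ that fixes $F$ pointwise and acts trivially on $\bC(Y)$. Moreover $\beta_X(F)=0$, and $\ord_F$ is trivial on $\bC(Y)$.
\end{lemma}

\begin{proof}
As $\delta\geq2$, Lemma \ref{lem:genus} gives a non-zero section of $K_{\widetilde Y}+(n-1)H_Y$. By \eqref{eq:classes}, its pull-back to $X_{\rm reg}$ is a section of
\[
\Omega^{n-1}_X\big((n-1)M\big)\simeq T_X\big(K_X+(n-1)M\big)\simeq T_X\big(-Q-(n-1)Z\big).
\]
So we get a non-zero section $\theta$ of $T_X(-Q)$ that vanishes along $Z$ and annihilates $\bC(Y)$. If $Q'\in|Q|$ has equation $s_{Q'}$, then $\xi_{Q'}:=s_{Q'}\theta$ is a non-zero vector field vanishing along $Q'$. It lies in the Lie algebra of the reductive group $G:=\Aut^0(X)$. As $G$ is connected and linear, $gQ\sim Q$ for all $g\in G$.

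Fix a component $F_0$ of $Q$. We claim that $\theta$ is generically transverse to $gF_0$ for some $g\in G$. Suppose not. Let $G_1\subseteq G$ be the subgroup preserving every $gF_0$, and let $G_2\subseteq G_1$ be the subgroup fixing $F_0$ pointwise. Then $\xi_Q\in\Lie G_2$. Since $G_1$ is normal in $G$ and $G_2$ is normal in $G_1$, the group $G_2$ is reductive. At a general point $p\in F_0$ it therefore acts faithfully on $T_pX$, which is the direct sum of the trivial representation $T_pF_0$ and a line. So the linear part of $\xi_Q$ at $p$ is non-zero and semisimple. But this linear part is $ds_Q\otimes\theta(p)$, and it is nilpotent because $\theta(p)\in T_pF_0$. This proves the claim.

For such a $g$, put $F=gF_0$ and $Q'=gQ$. Transversality shows that $F\not\subseteq Z$. As $Q'$ is reduced, it also shows that the linear part of $\xi_{Q'}$ at a general point of $F$ has a non-zero eigenvalue. Consider the algebraic subgroup of $G$ that fixes $\Supp Q'$ pointwise and acts trivially on $\bC(Y)$. Its Lie algebra contains $\xi_{Q'}$, so its identity component is not unipotent. Hence it contains a $\bG_m$.

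Embed $X$ equivariantly and non-degenerately in a projective space. The limits at $0$ and at $\infty$ of general points of $X$ sweep out two irreducible subvarieties, the source and the sink. They are disjoint, because they lie in the subspaces of lowest and highest weight. Near a general point of a fixed prime divisor the action is linearizable, with non-zero normal weight. So a fixed prime divisor is the source or the sink. Since $Q'$ is connected and reduced, we conclude that $Q'=F$.

The same local description shows that, after possibly inverting the action, $\ord_F$ assigns to each semi-invariant rational function its weight. Thus $\ord_F$ is trivial on $\bC(Y)$, and $\beta_X(F)$ is the Futaki invariant of a product test configuration. This invariant vanishes because $X$ is K-semistable.
\end{proof}

\begin{prop}\label{prop:dominant}
The map $\varphi$ is dominant.
\end{prop}

\begin{proof}
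Otherwise $d=n-1$ by Proposition \ref{prop:dim}. Let $F$ be as in Lemma \ref{lem:Gm}, and let $\tau=\sup\{s:\vol(-K_X-sF)>0\}$. Since $-K_X-\frac N2F\sim_\bQ(\frac N2-1)E$, we have $\tau\geq\frac N2>1$.

For $0\leq s<\tau$, let $p(s)$ be the restricted volume of $-K_X-sF$ along $F$. It is computed on a resolution, using the pull-back of $-K_X$ and the strict transform of $F$. By \cite[\S4.5]{LM09}, the numbers $p(s)/(n-1)!$ are the volumes of parallel slices of an Okounkov body, and
\[
\vol(-K_X-sF)=n\int_s^\tau p(u)\,du.
\]
By the Brunn--Minkowski inequality, $c:=(p/2)^{1/(n-1)}$ is concave on $[0,\tau)$.

We have $p(0)=\deg Q$, so $c(0)=N-b$ by \eqref{eq:deg}. Next, $-K_X-F\sim(n-1)H$. Some $x_i$ does not vanish along $F$, and $\ord_F$ is trivial on $\bC(Y)$. So every form of degree $m(n-1)$ that is non-zero on $Y$ gives a section of $m(n-1)H$ that is non-zero along $F$. Hence $p(1)\geq\delta(n-1)^{n-1}\geq2(n-1)^{n-1}$, that is, $c(1)\geq N-2$.

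The function $r$ of \eqref{eq:volQ} is piecewise linear on $[0,\frac N2]$, with vertices $(0,N-b)$, $(1,N-2)$ and $(\frac N2,0)$. By concavity, $c\geq r$. But \eqref{eq:alpha} gives
\[
2n\int_0^\tau c^{n-1}=V=2n\int_0^\infty r^{n-1}.
\]
Therefore $c=r$ and $S_X(F)=\alpha$. By Lemma \ref{lem:num}(3), $\beta_X(F)=1-\alpha>0$, a contradiction.
\end{proof}

\subsection{The limiting equations}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By Proposition \ref{prop:dominant}, a form in $R[x_0,\dots,x_n]$ with non-zero reduction does not vanish along $X$. So $\ord_X$ is the valuation given by the central fiber of $\bP^n_R=\Proj R[x_0,\dots,x_n]$. In other words, $\sX\dashrightarrow\bP^n_R$ is an isomorphism at the generic points of the central fibers. In particular $\varphi$ is birational.

As $\PP$ is proper, the center of the generic blow-up has equations $q,g\in R[x_0,\dots,x_n]$ of degrees $2,b$ whose reductions satisfy $q_0\neq0$ and $q_0\nmid g_0$. Since $\sX$ is normal,
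\[
H^0(\sX,-mK_{\sX/R})=\big((q,g)^m\,\bK[x]\big)_{mN}\cap R[x].
\]
For sufficiently divisible $m$, reduction thus identifies $H^0(X,-mK_X)$ with a subspace $R_m\subseteq\sS_{mN}$ as in Lemma \ref{lem:beta}, and $R_m\supseteq((q_0,g_0)^m)_{mN}$.

Suppose that $q_0$ and $g_0$ have a common factor. Then $q_0=\ell\ell'$ and $g_0=\ell g'$, where $\ell$ is linear and $\ell',g'$ are coprime of degrees $1$ and $b-1$. Let $F=\{\ell=0\}\subseteq\bP^n$ and $\Psi=\Phi_{1,b-1}$. For $s\geq1$, the space $R_m$ contains $\ell^{ms}\cdot((\ell',g')^m)_{m(N-s)}$, so $\phi_F(s)\geq\Psi(N-s)$. For $0\leq s\leq1$ we have $\phi_F(s)\geq\phi_F(1)\geq\Psi(n)$. The inequality $\phi_F(s)\geq\Psi(n)$ is strict near $0$, because $V>\Psi(n)$. Using \eqref{eq:Phi}, we get
\[
\int_0^\infty\phi_F-V\ >\ \Psi(n)+\int_0^n\Psi-V\ =\
\begin{cases}
\dfrac{(n-3)(n-1)^n+3(n-2)^n}{n+1}&\text{if }b=3,\\[2ex]
\dfrac{n(n-3)(n-1)^{n-1}}{n+1}&\text{if }b=2.
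\end{cases}
\]
The right side is non-negative. So $\beta_X(F)<0$ by Lemma \ref{lem:beta}, a contradiction.

Hence $C=\{q_0=g_0=0\}$ lies in $U$. The family $\sX'=\{vq=ug\}\subseteq\bF\times\Spec R$ has smooth generic fiber and integral central fiber $X_C$, so it is normal. The map $\sX\dashrightarrow\sX'$ is an isomorphism on the generic fibers and at the generic points of the central fibers, hence in codimension one. Both anticanonical divisors are relatively ample, so $\sX\simeq\sX'$.
\end{proof}

\section{K-moduli and VGIT}\label{sec:moduli}

We return to arbitrary degrees $2\leq a\leq b\leq n$.

\subsection{Computation of $\beta$-invariants}
A weight $w$ defines a divisorial valuation $\mathrm v_w$ on $\bP^n$, with $\mathrm v_w(P)=w(P)-k\min_iw_i$ for $P\in\sS_k$. Its log discrepancy is $-N\min_iw_i$. We extend $\beta$ to divisorial valuations by homogeneity. The next estimate holds even when the limit of $C$ under $w$ lies outside $U$.

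\begin{prop}\label{prop:weight}
Let $C=\{f=g=0\}$ be such that $X_C$ is $\bQ$-Fano. For every weight $w$,
\[
\beta_{X_C}(\mathrm v_w)\leq-\Big(\alpha-\frac\sigma a\Big)w(f)-\Big(\gamma-\frac\sigma b\Big)w(g).
\]
If $\ini f$ and $\ini g$ are coprime, then equality holds, and the associated graded ring of the anticanonical ring is the anticanonical ring of the blow-up along $\{\ini f=\ini g=0\}$.
\end{prop}

\begin{proof}
Let $R_m=(I^m)_{mN}$, and let $w(R_m)$ be the total weight of the decreasing filtration induced by $w$. By Lemma \ref{lem:beta},
\[
\beta_{X_C}(\mathrm v_w)=-\lim_m\frac{w(R_m)}{m\dim R_m}.
\]
In \eqref{eq:res}, give $e_j$ the weight $jw(f)+(m-j)w(g)$, and give $e_j'$ the weight $jw(f)+(m+1-j)w(g)$. Both maps are then filtered. The associated graded of the first map is the analogous map for $(\ini f,\ini g)$, which is injective whether or not these forms are coprime. So the total weight of the quotient filtration on $R_m$ is the difference of the total weights of the two free modules in degree $mN$. Each $\sS_k$ has total weight zero. Hence this difference is $c_mw(f)+c'_mw(g)$, where $c_m,c_m'$ depend only on $n,a,b,m$.

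The quotient filtration is contained in the filtration induced by $w$, so
\[
w(R_m)\geq c_mw(f)+c'_mw(g).
\]
If $\ini f$ and $\ini g$ are coprime, then $\gr_wR_m=((\ini f,\ini g)^m)_{mN}$ by comparing dimensions, and equality holds.

To find the limits of the coefficients, take $f=x_0^a$ and $g=x_1^b$. In this case $w(R_m)/(m\dim R_m)$ tends to the value of $w$ at the barycenter of $\Delta$, which is
\[
a\alpha w_0+b\gamma w_1-\sigma(w_0+w_1)=\Big(\alpha-\frac\sigma a\Big)w(f)+\Big(\gamma-\frac\sigma b\Big)w(g).\qedhere
\]
\end{proof}

From now on, $\PP^{\rm ss}$ refers to the slope $t_n$ if $(a,b)=(2,3)$, and to the Pl\"ucker polarization if $a=b$. The slope $t_n$ is ample by Lemma \ref{lem:num}(4) and Theorem \ref{benoist}. We have $\alpha-\frac\sigma a>0$ by Lemma \ref{lem:num}(1), and $\alpha=\gamma$ if $a=b$. So in these cases Proposition \ref{prop:weight} and \eqref{eq:HM} give
\begin{equation}\label{eq:KtoGIT}
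U^K\subseteq\PP^{\rm ss}.
\end{equation}

\subsection{Deformations of the blow-ups}

\begin{prop}\label{prop:open}
The morphism $\iota\colon[U^K/\PGL(N)]\to\sM^K_{n,V}$ is an open immersion.
\end{prop}

\begin{proof}
Let $C\in U^K$ and $X=X_C\subseteq\bF$. The Euler sequence of $\bF$ restricts to
\[
0\to\cO_X^{\oplus2}\to\cO_X(H)^{\oplus N}\oplus\cO_X(L)\oplus\cO_X(Q)\to T_\bF|_X\to0.
\]
The sheaves $\cO_X$, $\cO_X(H)$ and $\cO_X(L)$ have no higher cohomology by Kawamata--Viehweg vanishing. Also $H^1(\cO_X(Q))=0$, because $\cO_Q(Q)$ is the sheaf $\cO(a-b)$ on a hypersurface in $\bP^n$ and $n\geq3$. Hence $H^1(X,T_\bF|_X)=0$. So an embedding into $\bF$ of an infinitesimal deformation of $X$ extends over any small extension. The image is a relative Cartier divisor, which has class $L+aH$ since $H^1(\cO_\bF)=0$. As $H^0(\bF,L+aH)=v\sS_a\oplus u\sS_b$, it comes from a deformation of $(f,g)$. Thus $\iota$ is smooth.

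Since $X$ is an ample divisor in $\bF$ and $n\geq3$, the Lefschetz theorem gives $H^2(\bF,\bZ)\simeq H^2(X,\bZ)$. Together with $H^1(\cO_X)=0$, this shows $\Pic(X)=\bZ H\oplus\bZ L$. On $X$, both $H$ and $L$ are nef and not ample, so they span the nef cone. They are distinguished by $H^n=1\neq b(b-a)^{n-1}=L^n$. Hence any isomorphism $X_C\simeq X_{C'}$ preserves $H$ and $L$, and descends to an automorphism of $\bP^n$. This automorphism carries $C$ to $C'$, because $\pi_*\cO_X(L)\simeq\mathcal I_C(b)$ and $C$ has codimension two.

So $\iota$ is fully faithful on $\bC$-points. It is therefore representable, and its fibers are smooth with at most one point. An injective \'etale morphism is an open immersion.
\end{proof}

As $U$ is irreducible, $\sM^K_{n;a,b}$ is the closure of the image of $\iota$. If this image is closed, then it has a projective good moduli space. If moreover it is non-empty and \eqref{eq:KtoGIT} holds, then the induced map to $\PP\sslash\PGL(N)$ is proper and dominant. In that case
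\begin{equation}\label{eq:surj}
U^K\longrightarrow\PP\sslash\PGL(N)\quad\text{is surjective.}
\end{equation}

\subsection{Comparison of the moduli stacks}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main3}(2)]
Let $a=2$ and $b\in\{2,3\}$. By Lemma \ref{lem:num}(3) and Proposition \ref{prop:exist}, $U^K\neq\emptyset$. A K-polystable point of $\sM^K_{n;2,b}$ is the central fiber of a family as in Theorem \ref{thm:limit}, so it lies in the image of $\iota$. Every point of $\sM^K_{n;2,b}$ specializes to a K-polystable one, and the image of $\iota$ is open. Hence this image is all of $\sM^K_{n;2,b}$, which is therefore a smooth connected component of $\sM^K_{n,V}$.

It remains to show that $U^K=\PP^{\rm ss}$; normality and projectivity of the good moduli space then follow. We first check that $\PP^{\rm ss}\subseteq U$. At a point outside $U$, the two equations have a common linear factor, say $x_0$. The weight $(n,-1,\dots,-1)$ gives $w(f)\geq n-1$ and $w(g)\geq n-2$, so the point is unstable.

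Let $C\in\PP^{\rm ss}$. By \eqref{eq:surj}, some $C'\in U^K$ has the same image in the quotient. Choose a one-parameter subgroup that degenerates $C'$ to a point $C_0$ of the closed orbit in this fiber. We claim that $C_0\in U^K$, and may assume that the subgroup is non-trivial, given by a weight $w$. Since $C_0$ is semistable, it lies in $U$ and the Hilbert--Mumford weight is zero. By Proposition \ref{prop:weight}, $\beta_{X_{C'}}(\mathrm v_w)=0$ and the corresponding degeneration is $X_{C_0}$. The claim follows from Theorem \ref{known}(2). Finally, $C_0$ lies in the orbit closure of $C$, and $U^K$ is open and invariant. So $C\in U^K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We have shown that $U^K=\PP^{\rm ss}(t_n)$. The isomorphism of stacks matches closed points and stabilizers. So it matches K-polystable with GIT-polystable points, and K-stable with GIT-stable points. The numerical criterion is \eqref{eq:HM}. The last assertion follows from Theorem \ref{benoist}, Lemma \ref{lem:num}(4) and Theorem \ref{known}(3).
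\end{proof}

\subsection{Centers of higher degree}

\begin{proof}[Proof of Theorem \ref{main3}(1) and (3)]
Part (1) follows from Proposition \ref{prop:exist} and Lemma \ref{lem:num}(2).

For (3), let $a\geq4$ and $\alpha\leq1$. Suppose that every member of $\sM^K_{n;a,b}$ is some $X_C$. Then the image of $\iota$ is closed, and $U^K$ has the projective good quotient $\overline M:=\overline M^K_{n;a,b}$.

Assume first that $a=b$. Let $q$ be a non-degenerate quadratic form, so that $w(q)\leq0$ for all weights $w$. Let $\langle f',g'\rangle$ be a pencil of degree $a-2\geq2$ with smooth base locus; it is stable by Theorem \ref{benoist}. By \eqref{eq:HM}, the pencil $\langle qf',qg'\rangle$ is stable too. By \eqref{eq:surj} it lies in $U^K\subseteq U$, which is absurd.

Now assume that $a<b$, and let $\Gamma=\mathfrak S_{n+2}\subseteq\PGL(N)$ be as in Section \ref{sec:sym}. Its normalizer $\mathcal N$ is finite by Schur's lemma. By Luna's theorem \cite{Lun75}, for any affine $\PGL(N)$-variety $T$ the map $T^\Gamma\sslash\mathcal N\to T\sslash\PGL(N)$ is finite. Applying this over an affine cover of $\overline M$, we see that $(U^K)^\Gamma\to\overline M$ is finite. So $(U^K)^\Gamma$ is closed in $\PP$. Consider the curve of $\Gamma$-fixed points
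\[
s\longmapsto\big(p_2p_{a-2}+s\,p_a,\ \ p_2p_{b-2}+s\,p_b\big)\in\PP .
\]
At $s=\infty$ it passes through $C^{\rm sym}\in U^K$, so it lies entirely in $U^K$. Since $p_{a-2}\nmid p_{b-2}$, its value at $s=0$ is the point $(p_2p_{a-2},p_2p_{b-2})$. This point is not in $U$, a contradiction.
\end{proof}

\end{document}
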